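\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\GK}{\mathcal{GK}}
\newcommand{\cO}{\mathcal O}
\newcommand{\tS}{\widetilde S}
\newcommand{\tR}{\widetilde R}
\newcommand{\tG}{\widetilde G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large Deformations of Bihermitian Structures and the Classification of Bihermitian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{2020 \textit{Mathematics Subject Classification}. Primary 53D18; Secondary 53C55, 32J15.}
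\footnotetext{\textit{Key words and phrases}. bihermitian structures, generalized K\"ahler structures, Monge-Amp\`ere equation, Kato surfaces, locally conformally K\"ahler metrics}}

\begin{abstract}
We reduce the equations of a generalized K\"ahler structure on a compact complex surface, with a given non-zero Poisson structure and a given angle function, to a Hermitian Monge-Amp\`ere equation, and we describe all solutions. It follows that Goto's deformation theorem for K\"ahler Poisson surfaces holds for every value of the parameter if the Poisson structure has a zero, and up to an explicit sharp bound otherwise. We also determine the Lee classes of locally conformally K\"ahler metrics on all Kato surfaces. These results complete the classification of compact complex surfaces which admit a non-trivial bihermitian structure with the same orientation. In particular we decide which intermediate Kato surfaces are bihermitian; no example was known.
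\end{abstract}

\tableofcontents

\section{Introduction}
Let $S=(X,J)$ be a compact connected complex surface. A \emph{bihermitian structure} on $S$ is a triple $(J^+,J^-,h)$, where $J^+=J$, $J^-$ is a second complex structure, and the metric $h$ is Hermitian for both. We always assume that $J^+$ and $J^-$ give the same orientation. The structure is \emph{non-trivial} if $J^-\neq\pm J^+$ somewhere. It is \emph{generalized K\"ahler} if the fundamental forms satisfy
\begin{equation}\label{eq:GK}
-d^c_+\omega_+=d^c_-\omega_-=H,\qquad dH=0,
\end{equation}
where $d^c_\pm=i(\db_\pm-\pa_\pm)$. It satisfies the \emph{torsion condition} if in addition $H$ is exact. A generalized K\"ahler structure has a holomorphic Poisson structure $\beta\in H^0(S,K^{-1})$ \cite{AGG}, \cite{Hi1}, which we normalize by
\begin{equation}\label{eq:beta}
[J^+,J^-]\,h^{-1}=-4(\beta+\bar\beta).
\end{equation}
Its \emph{angle function} is $p=-\frac14\operatorname{tr}(J^+J^-)\in[-1,1]$. If $p>-1$, then $F=(\omega_++\omega_-)/(1+p)$ is a symplectic form. When $S$ is K\"ahler, we call the $(1,1)$-part of $[F]$ the \emph{class} of the structure.

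Goto \cite{Go} proved that a K\"ahler metric on a surface with a Poisson structure $\beta\neq0$ can be deformed, for small $t$, to bihermitian structures $(J,J^-_t,h_t)$ with the torsion condition. Del Pezzo surfaces had been treated by Hitchin \cite{Hi2}. A second proof is given in \cite{ABD}, and Gualtieri \cite{Gu} extended the construction to higher dimensions. These methods are perturbative: the Poisson structure has to be small compared with the K\"ahler class. Apart from special cases, such as toric manifolds \cite{Bou} and nowhere vanishing $\beta$ \cite{AGG}, \cite{St}, the existence theory has kept this restriction; see \cite{APS} for a recent account. Our first result gives the exact range on every K\"ahler surface.

Let $D$ be the zero divisor of $\beta$, let $\Omega_1$ be the real part of the meromorphic $2$-form $-i\beta^{-1}$, and put $V=\int_{X\setminus D}\Omega_1^2$. Thus $V=\infty$ unless $S$ is a torus or a K3 surface.

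\medskip\noindent
{\bf Theorem \ref{th:large}.} {\it Let $(S,\omega_0)$ be a compact K\"ahler surface with a holomorphic Poisson structure $\beta\ne0$, and put $t_0=(V/\int\omega_0^2)^{1/2}\in(0,\infty]$. There is a smooth family $(J,J^-_t,h_t)$, $|t|<t_0$, of bihermitian structures with the torsion condition, Poisson structure $t\beta$ and class $[\omega_0]$, which starts at the K\"ahler structure and satisfies
$$\frac{d}{dt}J^-_t\Big|_{t=0}=-2(\beta+\bar\beta)\,\omega_0 .$$
A structure with Poisson structure $t\beta$ and class $[\omega_0]$ exists if and only if $|t|\le t_0$. In particular, if $\beta$ has a zero, the family is defined for all $t\in\R$.}

\medskip
This follows from a theorem of Calabi-Yau type, which describes all non-trivial bihermitian conformal structures on K\"ahler surfaces.

\medskip\noindent
{\bf Theorem \ref{th:CY}.} {\it On a compact K\"ahler surface, the generalized K\"ahler structures with Poisson structure $\beta\neq0$ and $p>-1$ correspond bijectively, by $\alpha=[F]^{1,1}$ and $\nu=F^2$, to the pairs of a K\"ahler class $\alpha$ and a volume form $\nu$ such that $\nu<4\Omega_1^2$ on $X\setminus D$ and $\alpha^2=N-N^2/(4V)$, where $N=\int\nu$.}

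\medskip
Next we drop both the K\"ahler hypothesis and the condition (\ref{eq:GK}). Goto's theorem answers, for even $b_1$, the following question of Apostolov, Gauduchon and Grantcharov \cite{AGG}:
\begin{center}
Which compact complex surfaces are bihermitian in a non-trivial way?
\end{center}
For odd $b_1$, the minimal model must be a Hopf or a Kato surface \cite{Ap}, \cite{Dl3}, \cite{AD1}. Examples were found on Hopf surfaces \cite{AD1}, \cite{ABD}, \cite{SU}, on hyperbolic and certain parabolic Inoue surfaces \cite{FP1}, \cite{FP2}, and on blow-ups \cite{CG}. For intermediate Kato surfaces there was an obstruction \cite{AD3} but no example; see \cite{FP2} and the question at the end of \cite{Po}.

Apostolov, Bailey and Dloussky \cite{ABD} showed that a locally conformally K\"ahler (lcK) metric with a suitable Lee class yields a bihermitian structure, and they conjectured the converse. Brunella's lcK metrics on Kato surfaces \cite{Br} have large Lee classes which are not prescribed. Apostolov and Dloussky \cite{AD3} bounded the Lee classes of taming forms, and asked whether their bound is sharp and whether all these classes contain Lee forms of lcK metrics. We answer both questions affirmatively.

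Let $\tS$ be the infinite cyclic covering of $S$ and $g$ its contracting generator. A form $\eta$ on $\tS$ has \emph{weight} $\lambda>0$ if $g^*\eta=\lambda\eta$. It is then a form on $S$ with values in a flat line bundle $E_\lambda$. The number $k(S)\geq1$ is read off from the contracting germ of the minimal model (see section \ref{sec:Kato}). It equals $1$ for Hopf and Enoki surfaces.

\medskip\noindent
{\bf Theorem \ref{th:Lee}.} {\it If the minimal model of $S$ is a Kato surface, then $\tS$ has a K\"ahler form of weight $\lambda$ if and only if it has a taming symplectic form of weight $\lambda$, if and only if $\lambda<1/k(S)$.}

\medskip
We deduce the converse conjectured in \cite{ABD} and a complete answer to the question above.

\medskip\noindent
{\bf Theorem \ref{th:class}.} {\it A compact complex surface $S$ admits a non-trivial bihermitian structure if and only if one of the following holds:
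\begin{enumerate}
\item[\rm(a)] $b_1(S)$ is even and $H^0(S,K^{-1})\neq0$;
\item[\rm(b)] $b_1(S)$ is odd and $S$ has a disconnected effective anti-canonical divisor;
\item[\rm(c)] the minimal model of $S$ is a Hopf or a Kato surface, and $H^0(S,K^{-1}\otimes E_\lambda^*)\neq0$ for some $0<\lambda<1/k(S)$.
\end{enumerate}
It admits a non-trivial generalized K\"ahler structure if and only if {\rm(a)} or {\rm(b)} holds.}

\medskip\noindent
{\bf Theorem \ref{th:inter}.} {\it The intermediate Kato surface with germ $(aw^sz+P(w),w^k)$ admits a non-trivial bihermitian structure if and only if $k-1$ divides $s$ and $a$ is real with $0<a<k^{-2}$.}

\medskip
In section 2 we derive the Monge-Amp\`ere equation. We start from the description of bihermitian surfaces by closed $2$-forms in \cite{AGG}, and the analysis is supplied by theorems of Buchdahl and of Cherrier and Tosatti-Weinkove. The idea of prescribing the volume of a constrained symplectic form on a $4$-manifold is taken from Donaldson \cite{Do}. In sections 3 and 4 we solve the equation for even and odd $b_1$. In section 5 we study Kato surfaces. In section 6 we prove the classification, and section 7 contains applications. In case (c) we decide existence only, and do not parametrize the structures.

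\section{Generalized K\"ahler structures and the Monge-Amp\`ere equation}
Metrics and $2$-forms are regarded as maps $T\to T^*$, by contraction in the first argument, and bivectors as maps $T^*\to T$. Thus $\omega_\pm=hJ^\pm$. We use the following local result \cite{AGG}, \cite{Hi1}: for a generalized K\"ahler structure, $[J^+,J^-]h^{-1}$ is the real part of a $J^+$-holomorphic bivector and also of a $J^-$-holomorphic bivector.

Fix $0\neq\beta\in H^0(S,K^{-1})$, with zero divisor $D$, and put
$$\Omega=-i\beta^{-1}=\Omega_1+i\Omega_2,\qquad\text{so that}\qquad \Omega_2^{-1}=-2(\beta+\bar\beta).$$
For a volume form $\nu$ on $X$ we write $|\beta|^2_\nu=\nu/\Omega_1^2$. Locally $\Omega=dz_1\wedge dz_2/f$ with $f$ holomorphic, and $|\beta|_\nu^2$ is $|f|^2$ times a positive smooth function. Hence $|\beta|^2_\nu\,\Omega$ is smooth on $X$.

A smooth real function $p$ is \emph{admissible} if $(1-p^2)\Omega_1^2$ extends to a volume form $\mu_p$ on $X$. Then $|p|<1$ off $D$, $|p|=1$ on $D$, and $(1-p^2)\Omega$ is smooth. Near a point where $p=\pm1$ the form $(p\mp1)\Omega$ is therefore smooth. It follows that $dp\wedge\Omega=\db p\wedge\Omega$ is a smooth closed $(2,1)$-form on $X$.

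\begin{proposition}\label{prop:eq}
The map $(J,J^-,h)\mapsto(\omega_+,p)$ is a bijection from the generalized K\"ahler structures with Poisson structure $\beta$ to the pairs of a positive $(1,1)$-form $\omega$ and an admissible function $p$ such that
\begin{equation}\label{eq:main}
d\omega=-dp\wedge\Omega_1,\qquad \omega^2=\mu_p .
\end{equation}
If $p>-1$, then the torsion condition holds, $F$ is closed, and
\begin{equation}\label{eq:F}
F=\omega-(1-p)\Omega_1,\qquad F^2=2(1-p)\Omega_1^2,\qquad J^-=J-2(\beta+\bar\beta)F.
\end{equation}
\end{proposition}

\begin{proof}
At first we do not require $J^-$ to be integrable, and we assume only (\ref{eq:beta}). Put $\omega=\omega_+$. At a point of $X\setminus D$ write $p=\cos\vartheta$ with $0<\vartheta<\pi$. There is an $h$-orthogonal quaternionic triple $I_1=J$, $I_2$, $I_3=I_1I_2$ with $J^-=\cos\vartheta\, I_1-\sin\vartheta\, I_2$. Put $\phi_j=hI_j$. Since $[J,J^-]=-2\sin\vartheta\,I_3$, the equation (\ref{eq:beta}) says that $\Omega_2=\phi_3/\sin\vartheta$. As $\phi_2+i\phi_3$ has type $(2,0)$, this means $\Omega=(\phi_2+i\phi_3)/\sin\vartheta$. Hence
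\begin{equation}\label{eq:alg}
\omega^2=(1-p^2)\Omega_1^2,\qquad \omega_-=p\,\omega-(1-p^2)\Omega_1 .
\end{equation}
Conversely, let $\omega>0$ satisfy $\omega^2=\mu_p$. Then $\omega$, $\sin\vartheta\,\Omega_1$ and $\sin\vartheta\,\Omega_2$ are orthogonal self-dual forms of equal length for the metric of $\omega$, so they come from such a triple. The form $\omega_-$ defined by (\ref{eq:alg}) is smooth across $D$. By continuity it defines an orthogonal almost complex structure $J^-$ on $X$, and (\ref{eq:beta}) holds.

The triple $(J^-,\ \sin\vartheta\,I_1+\cos\vartheta\,I_2,\ I_3)$ is also quaternionic. Thus
$$\Omega^-=\omega+p\,\Omega_1+i\Omega_2$$
is a nowhere vanishing $(2,0)$-form for $J^-$ on $X\setminus D$. If the structure is generalized K\"ahler, then $\Omega_2^{-1}$ is the real part of a $J^-$-holomorphic bivector. So $\Omega^-$ is holomorphic, hence closed, and this is the first equation of (\ref{eq:main}).

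Conversely, if $\Omega^-$ is closed, then $J^-$ is integrable off $D$ and hence everywhere. Since $\omega_-=p\Re\Omega^--\Omega_1$, we have
$$d\omega_+=-\Re(dp\wedge\Omega),\qquad d\omega_-=\Re(dp\wedge\Omega^-).$$
The forms in parentheses have type $(2,1)$ for $J^+$ and $J^-$ respectively. Therefore $-d^c_+\omega_+=d^c_-\omega_-=dp\wedge\Omega_2$, which is closed.

If $p>-1$, this $3$-form is the differential of the smooth form $(p-1)\Omega_2$. The first two formulae of (\ref{eq:F}) follow from (\ref{eq:alg}), and $F=\Omega^--\Omega$ is closed. The last formula follows from $J=\Omega_2^{-1}\Omega_1$ and $J^-=\Omega_2^{-1}\Re\Omega^-$.
\end{proof}

\begin{lemma}\label{lem:cob}
For admissible $p$, the class $[\db p\wedge\Omega]\in H^1(S,K)$ vanishes if and only if $p$ is constant on $D$.
\end{lemma}

\begin{proof}
Suppose that $\db p\wedge\Omega=\db\eta$ with $\eta$ smooth. The function $\eta/\Omega$ is smooth and vanishes on $D$, and $p-\eta/\Omega$ is holomorphic, hence constant. Conversely, if $p=\pm1$ on all of $D$, take $\eta=(p\mp1)\Omega$.
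\end{proof}

The substitution $J^-\mapsto-J^-$ changes $(p,\beta)$ to $(-p,-\beta)$. So if $p$ is constant on $D$, we may arrange that $p>-1$.

A real $(1,1)$-form is \emph{pluriclosed} if it is $\pa\db$-closed, and a \emph{Gauduchon form} if it is also positive. Every compact surface has a Gauduchon form $\omega_G$. The elliptic operator $\varphi\mapsto\omega_G\wedge\ddb\varphi$ has index zero, and its kernel consists of the constants. Hence:
\begin{itemize}
\item[(L)] This operator is an isomorphism from functions modulo constants to $4$-forms with integral zero.
\end{itemize}
We use the following two theorems.

\begin{theorem}[Buchdahl \cite{Bu1}, \cite{Bu2}]\label{th:Bu}
Let $\chi$ be a pluriclosed form on a compact complex surface. Suppose that $\int\chi^2>0$, $\int\chi\wedge\omega_G>0$, and $\int_C\chi>0$ for every irreducible curve $C$ with $C^2<0$. Then $\chi+\ddb\varphi>0$ for some smooth function $\varphi$.
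\end{theorem}

\begin{theorem}[Cherrier \cite{Ch}, Tosatti-Weinkove \cite{TW}]\label{th:TW}
Let $\omega$ be a positive $(1,1)$-form and $\mu$ a volume form on a compact complex surface. There are a unique constant $c>0$ and a unique smooth positive form $\omega+\ddb\varphi$ with $(\omega+\ddb\varphi)^2=c\mu$.
\end{theorem}

The point of (\ref{eq:main}) is that its first equation becomes linear once $p$ is fixed.

\begin{proposition}\label{prop:solve}
Let $p$ be admissible, and let $\chi$ be a real $(1,1)$-form with $d\chi=-dp\wedge\Omega_1$. Then (\ref{eq:main}) has a positive solution $\omega=\chi+\ddb\varphi$ if and only if
\begin{equation}\label{eq:num}
\int\chi^2=\int\mu_p,\qquad \int\chi\wedge\omega_G>0,\qquad \int_C\chi>0
\end{equation}
for all irreducible curves $C$ with $C^2<0$. The solution $\omega$ is unique.
\end{proposition}

\begin{proof}
Since $\pa\chi=-\frac12\db p\wedge\Omega$, the form $\chi$ is pluriclosed. So the integrals in (\ref{eq:num}) do not change when we add $\ddb\varphi$, and the conditions are necessary. If they hold, then by Theorem \ref{th:Bu} we may assume $\chi>0$. Theorem \ref{th:TW} gives a unique solution of $\omega^2=c\mu_p$, and integration shows that $c=1$.
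\end{proof}

\section{Bihermitian structures on compact K\"ahler surfaces}
In this section $S$ is K\"ahler. For a solution of (\ref{eq:main}), the closed form $\db p\wedge\Omega=-2\pa\omega$ is $\db$-exact by the $\pa\db$-lemma. By Lemma \ref{lem:cob} there is no loss in assuming $p>-1$, as was already shown in \cite{AGG}. Let $\GK_\beta$ be the set of generalized K\"ahler structures on $S$ with Poisson structure $\beta$ and $p>-1$. If $D\neq0$, then $V=\infty$ and $H^0(S,K)=0$, and we read $1/V$ as $0$.

\begin{theorem}\label{th:CY}
The map $(J,J^-,h)\mapsto([F]^{1,1},F^2)$ is a bijection from $\GK_\beta$ to the set of pairs of a K\"ahler class $\alpha$ and a volume form $\nu$ such that
\begin{equation}\label{eq:CY}
|\beta|^2_\nu<4,\qquad \alpha^2=N-\frac{N^2}{4V},\qquad\text{where } N=\int\nu .
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{eq:F}), prescribing $F^2=\nu$ is the same as prescribing $p=1-\rho$, where $\rho=\frac12|\beta|^2_\nu$. The inequality $p>-1$ means $|\beta|_\nu^2<4$. Fix such a form $\nu$. Then $N<4V$, and $p$ is admissible with
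$$\mu_p=(1-\rho/2)\,\nu=\nu-\rho^2\Omega_1^2 .$$
By the Hodge decomposition, the smooth form $\rho\,\Omega$ can be written as
$$\rho\,\Omega=\eta+\pa b,$$
where $\eta$ is a holomorphic $2$-form and $b$ is a $(1,0)$-form. If $D\ne0$, then $\eta=0$. If $D=0$, then integration against $\bar\Omega$ gives $\eta=\frac N{2V}\Omega$. In both cases $\int(\Re\eta)^2=N^2/(4V)$.

The real $(1,1)$-forms with $d\chi=-dp\wedge\Omega_1=d(\rho\,\Omega_1)$ are exactly the forms
\begin{equation}\label{eq:chi}
\chi=\kappa-\Re\db b,
\end{equation}
where $\kappa$ is a closed real $(1,1)$-form. They satisfy
\begin{equation}\label{eq:coh}
\chi-\rho\,\Omega_1=\kappa-\Re\eta-d\Re b .
\end{equation}
Hence a solution $\omega=\chi+\ddb\varphi$ has class $\alpha=[\kappa]$. By the $\pa\db$-lemma, $\alpha$ determines $\chi$ up to forms $\ddb\varphi$. So by Proposition \ref{prop:solve} there is at most one structure with given $(\alpha,\nu)$, and there is one exactly when (\ref{eq:num}) holds.

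Integrating the square of (\ref{eq:coh}), we obtain
$$\int\chi^2+\int\rho^2\Omega_1^2=\alpha^2+\frac{N^2}{4V},\qquad\text{while}\qquad\int\mu_p+\int\rho^2\Omega_1^2=N.$$
Thus the first condition of (\ref{eq:num}) is the equation in (\ref{eq:CY}). It implies $\alpha^2>0$. Take $\omega_G$ to be a K\"ahler form. Then the other conditions read $\alpha\cdot[\omega_G]>0$ and $\alpha\cdot C>0$. By Theorem \ref{th:Bu}, applied to $\kappa$, they hold if and only if $\alpha$ is a K\"ahler class.
\end{proof}

\begin{theorem}\label{th:large}
Let $\omega_0$ be a K\"ahler form on $S$, and put $\alpha=[\omega_0]$ and $t_0=(V/\alpha^2)^{1/2}\in(0,\infty]$.
\begin{enumerate}
\item[\rm(1)] There is a smooth family $(J,J^-_t,h_t)\in\GK_{t\beta}$, $|t|<t_0$, of class $\alpha$, such that $J^-_0=J$, $h_0$ is the metric of $\omega_0$, and
$$\frac d{dt}J^-_t\Big|_{t=0}=-2(\beta+\bar\beta)\,\omega_0 .$$
These structures satisfy the torsion condition, and they are non-trivial for $t\neq0$.
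\item[\rm(2)] For real $t\neq0$, the set $\GK_{t\beta}$ contains a structure of class $\alpha$ if and only if $|t|\le t_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the Poisson structure $t\beta$, the conditions (\ref{eq:CY}) become
\begin{equation}\label{eq:CYt}
t^2|\beta|_\nu^2<4,\qquad \alpha^2=N-\frac{t^2N^2}{4V}.
\end{equation}

(1) For $|t|<t_0$ the equation has the solution
$$N_t=\frac{2\alpha^2}{1+\sqrt{1-t^2/t_0^2}}<\frac{4V}{t^2}.$$
Put $q=|\beta|^2_{\omega_0^2}$, and for $r>0$ consider the volume form
$$\nu_{r,t}=\frac{r\,\omega_0^2}{1+rt^2q/4}.$$
It satisfies the inequality in (\ref{eq:CYt}). Its integral has positive derivative in $r$. By monotone convergence the integral increases from $0$ to $4V/t^2$, which is $\infty$ for $t=0$. Hence there is a unique $r(t)$ for which it equals $N_t$. The function $r(t)$ is smooth and $r(0)=1$. Put $\nu_t=\nu_{r(t),t}$. For $t\neq0$, Theorem \ref{th:CY} gives a structure in $\GK_{t\beta}$ with data $(\alpha,\nu_t)$. Let $\omega_t$ be its fundamental form for $J$.

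We check that the family is smooth, also at $t=0$. The form $\rho\,\Omega$ of the previous proof is now $\frac t2|\beta|^2_{\nu_t}\Omega$. It is smooth in $t$ and vanishes at $t=0$. The same holds for $b_t$, if we choose it by the Green operator. Put
$$\chi_t=\omega_0-\Re\db b_t,\qquad \mu_t=\big(1-\tfrac14t^2|\beta|^2_{\nu_t}\big)\nu_t .$$
For every $t$, including $0$, the form $\omega_t$ is the unique positive form $\chi_t+\ddb\varphi$ with
$$(\chi_t+\ddb\varphi)^2-\mu_t=0.$$
The left hand side has integral zero for all $t$ and $\varphi$. Its linearization at the solution is $2\omega_t\wedge\ddb$, and $\omega_t$ is a Gauduchon form. By (L) and the implicit function theorem in H\"older spaces, $\omega_t$ is smooth in $t$. Finally (\ref{eq:F}) gives
$$J^-_t=J-2t(\beta+\bar\beta)\Big(\omega_t-\frac t2|\beta|^2_{\nu_t}\Omega_1\Big),$$
and the formula for the derivative follows.

(2) The maximum of $N-t^2N^2/(4V)$ is $V/t^2$, so $|t|\le t_0$ is necessary. If $|t|=t_0<\infty$, then $\nu=2\Omega_1^2/t^2$ satisfies (\ref{eq:CYt}).
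\end{proof}

\section{Generalized K\"ahler structures on non-K\"ahler surfaces}
In this section $b_1(S)$ is odd. A real $2$-form \emph{tames} $J$ if its $(1,1)$-part is positive. We recall a standard fact.

\begin{lemma}\label{lem:notame}
No closed $2$-form on $S$ tames $J$.
\end{lemma}

\begin{proof}
Since $b^+=2p_g$ \cite[Chapter IV]{BHPV}, the real parts of holomorphic $2$-forms span a maximal positive subspace of $H^2(X,\R)$. By subtracting one of them, we can make a closed taming form orthogonal to this subspace. It still tames $J$, so its square is positive. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:odd}
Let $b_1(S)$ be odd and $0\neq\beta\in H^0(S,K^{-1})$.
\begin{enumerate}
\item[\rm(1)] The angle function of a generalized K\"ahler structure with Poisson structure $\beta$ takes both values $\pm1$. In particular $D$ is disconnected.
\item[\rm(2)] Let $p$ be an admissible function which takes both values $\pm1$. There is exactly one $c\in\C$ with $|c|=1$ such that $p$ is the angle function of a generalized K\"ahler structure with Poisson structure $c\beta$. These structures are parametrized by a non-empty convex subset of $H^2(X,\R)$.
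\item[\rm(3)] If $D$ is disconnected, then such functions $p$ exist.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) This is known from \cite{AGG}. If it failed, we could assume $p>-1$, and $F$ would contradict Lemma \ref{lem:notame}.

(2) Since $D\ne0$, all plurigenera vanish. So $S$ is of class VII, with $b_1=h^{0,1}=1$ and $h^{0,2}=0$. Let $\theta$ be a closed real $1$-form which is not exact. Then $\theta^{0,1}$ spans $H^{0,1}$, and by Serre duality
$$\ell(\psi)=i\int\theta\wedge\psi$$
defines an isomorphism $H^1(S,K)\to\C$. The form $\gamma=i\,d\theta^{0,1}$ is real, exact and of type $(1,1)$. For every pluriclosed form $\chi$, Stokes' theorem gives
\begin{equation}\label{eq:ell}
\ell(\pa\chi)=\int\gamma\wedge\chi\in\R .
\end{equation}
If $\omega$ is a Gauduchon form, then $\ell(\pa\omega)\neq0$. Indeed, otherwise $\pa\omega=\db\eta$, and $\omega-\eta-\bar\eta$ is closed and tames $J$. The set of Gauduchon forms is convex, so we can choose the sign of $\theta$ such that $\ell(\pa\omega)>0$ for all of them.

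Thus (\ref{eq:main}) requires that $\ell(-\db p\wedge\Omega)>0$. This number is non-zero by Lemma \ref{lem:cob}, and it is multiplied by $c^{-1}$ when $\beta$ is replaced by $c\beta$. This determines $c$, and we may assume $c=1$.

Rescale a Gauduchon form $\omega_G$ so that $\ell(\pa\omega_G)=\ell(-\frac12\db p\wedge\Omega)$. Every $(2,0)$-form is $\pa$-exact because $h^{0,2}=0$. Hence
$$-\tfrac12\db p\wedge\Omega=\pa\omega_G+\db\pa b$$
for some $(1,0)$-form $b$. The real $(1,1)$-forms with $d\chi=-dp\wedge\Omega_1$ are therefore the forms
$$\chi=\omega_G-2\Re\db b+\kappa,$$
where $\kappa$ is a closed real $(1,1)$-form. Since $h^{0,2}=0$, every class in $H^2(X,\R)$ contains such a form $\kappa$. Since $\theta^{0,1}$ spans $H^{0,1}$, it is unique up to forms $r\gamma+\ddb\varphi$ with $r\in\R$.

Fix $\kappa$, and put $\chi_r=\chi+r\gamma$ and $m=\ell(\pa\omega_G)>0$. By (\ref{eq:ell}),
$$\int\chi_r^2=\int\chi^2+2mr,\qquad \int\chi_r\wedge\omega_G=\int\chi\wedge\omega_G+mr .$$
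There is exactly one $r_1$ with $\int\chi_{r_1}^2=\int\mu_p$, and exactly one $r_0$ with $\int\chi_{r_0}\wedge\omega_G=0$. By (L), some form $\chi_{r_0}+\ddb\varphi$ is primitive for $\omega_G$, hence anti-self-dual. So $\int\chi_{r_0}^2\le0$, and therefore $r_1>r_0$. Thus $\chi_{r_1}$ satisfies the first two conditions of (\ref{eq:num}). By Proposition \ref{prop:solve}, the solutions of (\ref{eq:main}) correspond bijectively to the classes $[\kappa]$ such that
$$\int_C\omega_G+[\kappa]\cdot C>0$$
for all irreducible curves $C$ with $C^2<0$. This set is convex and contains $0$.

(3) Write $D=D_++D_-$, where $D_\pm\neq0$ are disjoint, and fix a volume form $\nu$. Choose cut-off functions $0\le\psi_\pm\le1$, equal to $1$ near $D_\pm$, with disjoint supports in $\{|\beta|_\nu<1\}$. Then $p=(\psi_+-\psi_-)(1-|\beta|^2_\nu)$ is as required.
\end{proof}

\section{Locally conformally K\"ahler structures on Kato surfaces}\label{sec:Kato}
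We first recall the structure of a Kato surface $S$ \cite{Dl1}. It is a minimal surface, built from an iterated blow-up $\pi:\widehat B\to B$ of a ball in $\C^2$ over the origin and an embedding $\sigma:\overline B\to\widehat B$ with $\sigma(0)$ on the last exceptional curve. The covering $\tS$ is a chain of copies $W_n$, $n\in\mathbb Z$, of $\widehat B\setminus\sigma(B)$, and $g(W_n)=W_{n+1}$. The iterates of $f=\pi\circ\sigma$ converge to $0$.

Let $R\subset S$ be the union of the rational curves. Its preimage $\tR\subset\tS$ is a locally finite union of compact rational curves. Let $U$ be the interior of $\bigcup_{n\ge0}W_n$. Blowing down gives a holomorphic map $\varpi:U\to B$, biholomorphic over $B\setminus\{0\}$, such that
\begin{equation}\label{eq:Kato}
\varpi\circ g=f\circ\varpi,\qquad \tS=\bigcup_{n\geq0}g^{-n}U,\qquad \tR=\bigcup_{n\geq0}g^{-n}\varpi^{-1}(0).
\end{equation}
In suitable coordinates the germ of $f$ has one of the following forms (\cite{DK}, \cite{Fa}, \cite{Dl2}; see the summary in \cite{To}). Here $s\geq1$, and $P$ is a polynomial with $P(0)=0$.
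\begin{itemize}
\item[(E)] \emph{Enoki surfaces:} $f=(\tau^sw^sz+P(w),\,\tau w)$ with $0<|\tau|<1$. We put $k=1$.
\item[(I)] \emph{Intermediate surfaces:} $f=(aw^sz+P(w),\,w^k)$ with $a\in\C^*$ and $k\geq2$.
\item[(IH)] \emph{Inoue-Hirzebruch surfaces:} $f=(z^{a_{11}}w^{a_{12}},\,z^{a_{21}}w^{a_{22}})$, where $A=(a_{ij})\in GL(2,\mathbb Z)$ has non-negative entries and $A^2$ has positive entries. We let $k>1$ be the largest eigenvalue of $A$.
\end{itemize}
This defines $k(S)=k$, and we use the same number for blow-ups of $S$. We replace $B$ by a small ball, for a suitable norm in these coordinates, such that $f(B)\Subset B$, and we replace $U$ by its preimage. Then (\ref{eq:Kato}) still holds.

We shall use the Green function and its foliation \cite{DO}, which also give the bound in \cite{AD3}. In cases (E) and (I) put $Z=\{w=0\}$ and $G=\log|w|$. In case (IH) put $Z=\{zw=0\}$ and $G=c_1\log|z|+c_2\log|w|$, where $(c_1,c_2)A=k(c_1,c_2)$ and $c_j>0$. Then $f^{-1}(Z)=Z$ and $f^2(Z)=\{0\}$. We have $G\circ f=G+\log|\tau|$ in case (E), and $G\circ f=kG$ otherwise. By these rules $G\circ\varpi$ extends to a plurisubharmonic function $\tG$ on $\tS$, which is negative if $k>1$. It is pluriharmonic off $\tR$, and $e^{\tG}$ is continuous with zero set $\tR$.

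Let $\mathcal B=\C^2\setminus Z$ in case (E), and $\mathcal B=\{G<0\}\setminus Z$ otherwise. The normal forms show that $f$ is a local biholomorphism of $\mathcal B$, and that $f^n\to0$ locally uniformly on $\mathcal B$. Hence the maps $g^{-n}\circ\varpi^{-1}\circ f^n$, for large $n$, define a surjective local biholomorphism $\mathcal B\to\tS\setminus\tR$. On the universal covering of $\mathcal B$ we use the coordinates $(\zeta,\eta)=(z,\log w)$, or $(\log z,\,c_1\log z+c_2\log w)$ in case (IH). We obtain a surjective local biholomorphism
\begin{equation}\label{eq:Phi}
\Phi:\C\times\Sigma\to\tS\setminus\tR,\qquad \tG\circ\Phi(\zeta,\eta)=\Re\eta,
\end{equation}
where $\Sigma$ is $\C$ or a half plane.

For $0<\lambda<1$ we define
$$v_\lambda=\exp\Big(\frac{\log\lambda}{\log|\tau|}\,\tG\Big)\ \text{ in case (E)},\qquad v_\lambda=(-\tG)^{\log\lambda/\log k}\ \text{ otherwise}.$$
This is a continuous plurisubharmonic function of weight $\lambda$, with zero set $\tR$. Off $\tR$ it is smooth, and $\ddb v_\lambda$ is a positive multiple of $i\pa\tG\wedge\db\tG$.

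The product of a form of weight $\lambda$ and a current of weight $\lambda^{-1}$ descends to $S$, where it can be integrated. The next lemma is the main step.

\begin{lemma}\label{lem:closed}
Let $0<\lambda<1$, and let $T$ be a positive $(1,1)$-current on $\tS$ of weight $\lambda^{-1}$ with $\pa\db T=0$. Then $dT=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: $T\wedge i\pa\tG\wedge\db\tG=0$ off $\tR$.} Let $\varrho$ be a smooth probability density supported in $[1,2]$, and put
$$M(x,y)=\int\max(x,ry)\,\varrho(r)\,dr\qquad(y>0).$$
The function $M$ is smooth and convex, with $M_x\ge0$ and $0\le M_y\le2$. It equals $x$ for $x\geq2y$, and a constant multiple of $y$ for $x\le y$. Let $e$ be a smooth positive function of weight $\lambda$, and let $\delta>0$. Then $M(v_\lambda,\delta e)$ has weight $\lambda$. It is smooth on $\tS$, because it is a multiple of $e$ near $\tR$. By convexity,
$$\ddb M(v_\lambda,\delta e)\geq-\delta\,\omega'$$
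for a positive form $\omega'$ of weight $\lambda$ which does not depend on $\delta$. Hence
$$0=\int_ST\wedge\ddb M(v_\lambda,\delta e)\ \geq\int_{\{v_\lambda>2\delta e\}}T\wedge\ddb v_\lambda-\delta\int_ST\wedge\omega' .$$
Letting $\delta\to0$, we see that the positive measure $T\wedge\ddb v_\lambda$ vanishes on $S\setminus R$.

\emph{Step 2: $T$ is closed off $\tR$.} By Step 1, the coefficient of $i\,d\zeta\wedge d\bar\zeta$ in $\Phi^*T$ vanishes. By positivity the mixed coefficients vanish too. So $\Phi^*T=m\,i\,d\eta\wedge d\bar\eta$ with $m\geq0$, and $\pa_\zeta\pa_{\bar\zeta}m=0$. If we integrate $m$ against a non-negative test function of $\eta$, we obtain a non-negative harmonic function of $\zeta\in\C$, which must be constant. Thus $m$ is independent of $\zeta$, and $\Phi^*T$ is closed.

\emph{Step 3: the part on $\tR$.} By the Skoda-El Mir theorem \cite[Chapter III]{De}, the current $\mathbf 1_{\tS\setminus\tR}T$ is closed on $\tS$. So $T'=\mathbf 1_{\tR}T$ is positive and $\pa\db$-closed. Near a smooth point of $\tR$ choose coordinates with $\tR=\{z_2=0\}$. The coefficients of $T'$ are measures on $\tR$, so for every test function $\phi$,
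$$0=\int T'\wedge\ddb(\phi|z_2|^2)=\int\phi\,T'\wedge i\,dz_2\wedge d\bar z_2 .$$
As in Step 2, it follows that $T'=m[\tR]$ near the point, where $m\geq0$ is a harmonic function on $\tR$. Each component of the smooth part of $\tR$ is $\C P^1$ minus finitely many points, so $m$ is constant on it. Therefore $T'=\sum m_j[C_j]+T''$, where the $C_j$ are the components of $\tR$, and $T''$ is positive, $\pa\db$-closed and has discrete support. Testing $T''$ with $\phi\,(|z_1|^2+|z_2|^2)$, in coordinates centered at a point of its support, gives $T''=0$. Hence $T'$ is closed.
\end{proof}

\begin{lemma}\label{lem:van}
We have $H^2(S,\cO(E_\lambda))=0$ for all $\lambda>0$, and $H^1(S,\cO(E_\lambda))=0$ for $\lambda>1$.
\end{lemma}

\begin{proof}
A holomorphic $2$-form on $\tS$ of weight $c$ gives a form $\phi\,dz\wedge dw$ on $B\setminus\{0\}$, which extends to $B$. It satisfies $c^n\phi=(\phi\circ f^n)\det df^n$. Since $\det df(0)=0$, the right hand side decays faster than any exponential, so $\phi=0$. Serre duality gives the first assertion. In the same way, a holomorphic function of weight $\lambda>1$ satisfies $\phi=\lambda^{-n}\phi\circ f^n$ on $B$, and so it vanishes. The second assertion now follows from $\chi(\cO(E_\lambda))=\chi(\cO)=0$.
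\end{proof}

\begin{lemma}\label{lem:psh}
Let $0<\lambda<1/k$. A plurisubharmonic function $u\not\equiv-\infty$ on $\tS$ of weight $\lambda^{-1}$ is zero.
\end{lemma}

\begin{proof}
The function $u\circ\varpi^{-1}$ on $B\setminus\{0\}$ extends to a plurisubharmonic function on $B$, which we also call $u$. We have $u=\lambda^nu\circ f^n$ on $B\setminus Z$. Since $u$ is bounded above on $f(B)$, it follows that $u\le0$.

Choose $c>0$ such that $e^{-cu}$ is integrable on $f(B)$, and let $Y\subset B\setminus Z$ be compact. By (\ref{eq:Kato}), $f^n$ is injective on $Y$. Write $f^j=(z_j,w_j)$. On $Y$ we have $\big|\log|w_j|\big|\le C(j+1)k^j$, and in case (IH) the same holds for $z_j$. The Jacobian of $f$ is a monomial in $w$, or in $z$ and $w$ in case (IH). So $|\det df^n|^2\geq e^{-C'n^2k^n}$ on $Y$. By a change of variables,
$$\int_Ye^{-c\lambda^{-n}u}=\int_Ye^{-cu\circ f^n}\le e^{C'n^2k^n}\int_{f(B)}e^{-cu}.$$
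Since $\lambda^nn^2k^n\to0$, this forces $u\geq0$ almost everywhere on $Y$. Hence $u=0$ on $B$, and so on $\tS$.
\end{proof}

\begin{theorem}\label{th:Lee}
Let $S$ be a surface whose minimal model is a Kato surface, and let $\lambda>0$. The following conditions are equivalent:
\begin{enumerate}
\item[\rm(1)] $\tS$ has a K\"ahler form of weight $\lambda$;
\item[\rm(2)] $\tS$ has a closed $2$-form of weight $\lambda$ which tames $J$;
\item[\rm(3)] $\lambda<1/k(S)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2).

The implication from (2) to (3) is the bound of \cite{AD2}, \cite{AD3}, and we recall its proof. By Lemma \ref{lem:notame} we have $\lambda\ne1$. The $(1,1)$-part $\omega$ of the taming form is pluriclosed. If $u$ is plurisubharmonic of weight $\lambda^{-1}$, then $\int_S\ddb u\wedge\omega=0$, so $u$ is pluriharmonic. For $\lambda>1$ this is contradicted by $v_{1/\lambda}$. For $1/k\le\lambda<1$ it is contradicted by $-(-\tG)^\varepsilon$, where $k^\varepsilon=\lambda^{-1}$ and $0<\varepsilon\le1$. Both functions are pulled back from the minimal model.

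Assume (3). The blow-up of an lcK surface at a point has an lcK metric with the same Lee class \cite{Tr}, \cite{Vu}, so we may assume that $S$ is minimal. We use the duality method of \cite{HL}, \cite{Ot}. Suppose that (1) fails. In the space of smooth real $(1,1)$-forms of weight $\lambda$, the open cone of positive forms does not meet the subspace of closed forms. By the Hahn-Banach theorem there is a positive current $T\neq0$ of weight $\lambda^{-1}$ which annihilates this subspace. In particular $\pa\db T=0$, so $T$ is closed by Lemma \ref{lem:closed}.

Since $H^2(S,\cO(E_\lambda))=0$, every closed real $2$-form of weight $\lambda$ is cohomologous to one of type $(1,1)$. Hence $T$ annihilates $H^2(X,E_\lambda)$. By Poincar\'e duality $T=d(\xi+\bar\xi)$, where $\xi$ is a $(0,1)$-current of weight $\lambda^{-1}$. Comparing types, we have $\db\xi=0$. By Lemma \ref{lem:van}, $\xi=\db\phi$ with $\phi$ of the same weight. So $T=\ddb u$, where $u=2\Im\phi$ is plurisubharmonic of weight $\lambda^{-1}$. Lemma \ref{lem:psh} gives $u=0$, which contradicts $T\ne0$.
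\end{proof}

\section{Bihermitian structures on compact complex surfaces}
We now consider non-trivial bihermitian structures without the condition (\ref{eq:GK}). We need four known results.
\begin{itemize}
\item[(F1)] The sum of the Lee forms of $(J^+,h)$ and $(J^-,h)$ is closed, and the local metrics conformal to $h$ for which it vanishes are generalized K\"ahler. They differ by constant factors, so they form a metric with values in an oriented flat real line bundle $E$. If $b_1(S)$ is even, then $E$ is trivial. (See \cite[Lemmas 1 and 4]{AGG} and \cite[section 1]{ABD}.)
\item[(F2)] If $b_1(S)$ is odd, then the minimal model of $S$ is a Hopf or a Kato surface \cite{Ap}, \cite{Dl3}, \cite{AD1}.
\item[(F3)] Let the minimal model of $S$ be a Hopf surface. Choose $g$ so that a contraction in the fundamental group induces a positive power of $g$. Then Theorem \ref{th:Lee} holds for $S$, with $k(S)=1$. (See \cite[Propositions 4.3 and 5.1]{AD2}, and \cite{Tr}, \cite{Vu} for blow-ups.)
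\item[(F4)] Let $S$ be a surface of class VII. If $\tS$ has a K\"ahler form of weight $\lambda$ and $H^0(S,K^{-1}\otimes E_\lambda^*)\neq0$, then $S$ has a non-trivial bihermitian structure with $E=E_\lambda$ \cite[Theorem 1.1]{ABD}.
\end{itemize}

\begin{proposition}\label{prop:twist}
Let the minimal model of $S$ be a Hopf or a Kato surface, and let $\lambda\neq1$. Then $S$ has a non-trivial bihermitian structure with $E=E_\lambda$ if and only if $H^0(S,K^{-1}\otimes E_\lambda^*)\neq0$ and $\lambda<1/k(S)$.
\end{proposition}

\begin{proof}
The conditions are sufficient by Theorem \ref{th:Lee}, (F3) and (F4).

Suppose that there is such a structure. Proposition \ref{prop:eq} is local, so it applies to the generalized K\"ahler metric of weight $\lambda$ on $\tS$. The forms $\omega$ and $\Omega$ have weight $\lambda$, and $\omega$ is pluriclosed. The function $p$ is defined on $S$, and $\beta$ is a non-zero section of $K^{-1}\otimes E_\lambda^*$, with divisor $D$.

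We claim that $p$ is constant on $D$ (compare \cite[section 2]{FP2}). We may assume that $D\neq0$. By the proof of Lemma \ref{lem:cob} it suffices to show that $H^1(S,K\otimes E_\lambda)=0$, or dually that $H^1(S,\cO(E_\lambda^*))=0$. The group $H^2(S,\cO(E^*_\lambda))$ is dual to $H^0(S,\cO(-D))=0$. If $\phi$ is a holomorphic function of weight $\lambda^{-1}$, then $\int_S\ddb|\phi|\wedge\omega=0$. So $|\phi|$ is pluriharmonic, $\phi$ is constant, and $\phi=0$ because $\lambda\neq1$. Since $\chi(\cO(E_\lambda^*))=0$, the claim follows.

We may thus assume $p>-1$. Then $F$ is a closed form of weight $\lambda$ which tames $J$. By Theorem \ref{th:Lee} and (F3) we have $\lambda<1/k(S)$.
\end{proof}

Together with (F2), (F3) and Theorem \ref{th:Lee}, this gives the converse of (F4), which was conjectured in \cite{ABD}.

\begin{corollary}
If a compact complex surface has a non-trivial bihermitian structure whose flat bundle $E$ is not trivial, then it has a K\"ahler form with values in $E$.
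\end{corollary}

\begin{theorem}\label{th:class}
A compact complex surface $S$ admits a non-trivial bihermitian structure with the same orientation if and only if one of the following holds:
\begin{enumerate}
\item[\rm(a)] $b_1(S)$ is even and $H^0(S,K^{-1})\neq0$;
\item[\rm(b)] $b_1(S)$ is odd and $S$ has a disconnected effective anti-canonical divisor;
\item[\rm(c)] the minimal model of $S$ is a Hopf or a Kato surface, and $H^0(S,K^{-1}\otimes E_\lambda^*)\neq0$ for some $0<\lambda<1/k(S)$.
\end{enumerate}
The structure can be chosen to be generalized K\"ahler if and only if {\rm(a)} or {\rm(b)} holds.
\end{theorem}

\begin{proof}
A surface with even $b_1$ is K\"ahler \cite{Bu1}. So the last assertion follows from Theorem \ref{th:large} (or \cite{Go}) and Theorem \ref{th:odd}. By (F1), a bihermitian structure with trivial $E$ is conformal to a generalized K\"ahler structure. By (F1), (F2) and Proposition \ref{prop:twist}, a structure with non-trivial $E$ exists exactly in case (c).
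\end{proof}

\section{Applications}
\subsection{Bihermitian structures on rational and ruled surfaces}
The space of generalized K\"ahler structures with given $\beta$ and $[F]$ is the analogue of a K\"ahler class \cite{ASU}. It is defined by a non-linear equation, and in general it may have non-trivial topology \cite{APS}. The following result applies, for instance, to all del Pezzo and Hirzebruch surfaces.

\begin{corollary}
Let $S$ be a compact K\"ahler surface, let $\beta\ne0$ be a holomorphic Poisson structure with a zero, and let $\alpha\in H^2(X,\R)$. The set of structures in $\GK_\beta$ with $[F]=\alpha$ is non-empty if and only if $\alpha$ is a K\"ahler class. In that case it is contractible in the $C^\infty$ topology.
\end{corollary}

\begin{proof}
Since $h^{2,0}=0$, the first assertion follows from Theorems \ref{th:CY} and \ref{th:large}. The map $F\mapsto F^2$ is a continuous bijection onto the convex set of volume forms with $|\beta|_\nu^2<4$ and $\int\nu=\alpha^2$. The form (\ref{eq:chi}) and $\mu_p$ depend continuously on $\nu$. So the inverse map is continuous by the implicit function theorem, as in the proof of Theorem \ref{th:large}.
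\end{proof}

\subsection{Bihermitian structures on intermediate Kato surfaces}
\begin{theorem}\label{th:inter}
Let $S$ be the intermediate Kato surface with germ $f=(aw^sz+P(w),w^k)$. Then $S$ admits a non-trivial bihermitian structure if and only if $k-1$ divides $s$ and $a$ is real with $0<a<k^{-2}$.
\end{theorem}

The necessity of these conditions is the obstruction of \cite{AD3}. The existence is new.

\begin{proof}
All curves of $S$ lie in $R$, which is connected and has a negative definite intersection matrix \cite{Dl1}. We repeat the computation of the twisted anti-canonical sections from \cite{DO}.

A non-zero section of $K^{-1}\otimes E_\lambda^*$ is the same as a meromorphic $2$-form on $\tS$ of weight $\lambda$ without zeros. Its poles lie in $\tR$, so on $B$ it is $\phi\,w^{-m-1}dz\wedge dw$, with $\phi$ holomorphic and $\phi(0)\neq0$. Since
$$f^*(w^{-m-1}dz\wedge dw)=ak\,w^{s-km-1}dz\wedge dw,$$
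we must have $s=(k-1)m$ and $\lambda=ak$.

Conversely, if these equations hold, then $\varpi^*(w^{-m-1}dz\wedge dw)$ extends to a meromorphic form of weight $\lambda$. Its divisor $-D$ on $S$ is non-zero and supported in $R$. For each component $C$ of $R$ we have $D\cdot C=-K\cdot C\le0$, by the adjunction formula and minimality. As $R$ is negative definite and connected, $D$ is effective and its support is $R$.

Hence case (b) of Theorem \ref{th:class} never occurs, and case (c) occurs exactly when $k-1$ divides $s$ and $0<ak<1/k$.
\end{proof}

For example, the germ $(awz+w,\,w^2)$ defines an intermediate surface with $b_2=2$. It has a non-trivial bihermitian structure exactly for $0<a<1/4$.

\subsection{Bihermitian structures on Hopf and Inoue surfaces}
On a diagonal primary Hopf surface, a parabolic Inoue surface or a hyperbolic Inoue surface, the form $dz\wedge dw/(zw)$ defines a disconnected anti-canonical divisor. By Theorem \ref{th:odd}, every admissible function which takes both values $\pm1$ is the angle function of a generalized K\"ahler structure. On a Hopf surface we have $b_2=0$, so the structure is determined by its Poisson structure and its angle function.

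The parabolic Inoue surfaces in \cite{FP1}, \cite{FP2} satisfy a reality condition, which arises there from anti-self-duality. Only these parabolic Inoue surfaces appear in the list in \cite[section 4]{Po}. Theorem \ref{th:odd} shows that bihermitian structures exist without this condition.

Half Inoue surfaces and the remaining Enoki surfaces have no non-trivial bihermitian structure (see \cite[section 2]{FP2}). Thus we obtain the following list.

\begin{corollary}
A Kato surface admits a non-trivial bihermitian structure if and only if it is a parabolic Inoue surface, a hyperbolic Inoue surface, or an intermediate surface which satisfies the conditions of Theorem \ref{th:inter}.
\end{corollary}

\end{document}
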